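\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\HZ}{\operatorname{Homeo}_{\Z}(\R)}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{Property (TT) and actions on quasi-trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A group with Kazhdan's property (T) has bounded orbits whenever it acts on a tree. Both sides of this implication have standard coarse versions: property (TT) of Burger--Monod, which says that all unitary quasi-cocycles are bounded, and property (QFA) of Manning, which says that all quasi-actions on trees have bounded orbits. We show that (TT) does not imply (QFA). In fact, every countable group embeds in a finitely generated simple group which has a cobounded action of general type on a quasi-tree, but has no unbounded quasi-cocycle for any isometric representation on a uniformly convex Banach space. Our proofs use ultrametric spaces whose distances are lifts of circle homeomorphisms. We also show that the quasi-tree is the only non-trivial hyperbolic structure on such a group.
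\end{abstract}

\section{Introduction}

Groups which act on negatively curved spaces tend to have unbounded quasi-cocycles. This principle is the source of most non-vanishing theorems in second bounded cohomology, and it has been established under a variety of hypotheses. It holds for actions on trees \cite{watatani,ms}, for actions on hyperbolic graphs of bounded valence \cite{mms}, for actions with two independent, inequivalent loxodromic elements \cite{bf}, and for actions satisfying a weak form of proper discontinuity \cite{hamenstadt,ho}. In the last case, Bestvina--Bromberg--Fujiwara extended the theory to coefficients in uniformly convex Banach spaces \cite{bbf}.

A group has \emph{property (TT)} if all of its quasi-cocycles into unitary representations are bounded. Burger--Monod proved this strengthening of property (T) for lattices in simple Lie groups of higher rank (\cite{bm1,bm2}; see also \cite{monod,ozawa}). These lattices are also rigid with respect to hyperbolic spaces. Manning showed that $\SL_n(\Z)$, $n\geq 3$, has \emph{property (QFA)}, meaning that each of its quasi-actions on a tree has bounded orbits \cite{manning}. Haettel later showed that a lattice in a higher rank simple Lie group never acts on a hyperbolic space with a loxodromic element (\cite{haettel}; see also \cite{bcfs}). This last condition is now called \emph{property (NL)} \cite{bfg}.

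These results lead to the question of whether the principle holds with no additional hypothesis. That is, does (TT) imply (NL), or at least (QFA)? The implication (TT)$\Rightarrow$(QFA) would be the coarse form of Watatani's theorem that (T) implies Serre's property (FA) \cite{watatani}. Property (T) itself does not imply (QFA), because Kazhdan groups can have unbounded quasimorphisms (see the appendix by Monod--R\'emy to \cite{manning}), but such groups fail (TT). To our knowledge, both forms of the question have remained open. We answer them in the negative.

\begin{thm}\label{thm:main}
Every countable group embeds in a simple group $G$ with four generators such that:
\begin{itemize}
\item $G$ has a Cayley graph $X$, with respect to an infinite generating set, which is quasi-isometric to a tree, and the action $G\curvearrowright X$ is of general type;
\item for every isometric representation of $G$ on a uniformly convex Banach space $E$, every quasi-cocycle $G\to E$ is bounded;
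\item $G$ is a product of finitely many cyclic subgroups.
\end{itemize}
In particular, $G$ has property (TT), but has neither property (QFA) nor property (NL).
\end{thm}

We also determine the poset $\mathcal H(G)$ of cobounded hyperbolic actions of these groups.

\begin{thm}\label{thm:poset}
The group $G$ in Theorem \ref{thm:main} may be chosen so that, whenever $G$ acts on a hyperbolic space $Y$ with a loxodromic element, the orbit maps $X\to Y$ are quasi-isometric embeddings. Thus $\mathcal H(G)$ consists of the trivial structure and the class of $G\curvearrowright X$.
\end{thm}

Earlier examples of groups with a unique non-trivial hyperbolic structure appear in \cite{abo,bcfs}. We do not know whether a finitely presented group can have (TT) without having (QFA), nor whether Ozawa's stronger property (TTT) \cite{ozawa} implies (QFA).

\subsection{About the proofs}

If a group acts on a tree and fixes the two ends of a line, then its translation along the line is measured by a homomorphism. In a quasi-tree it is only measured by a quasimorphism. We exploit this difference by arranging for the quasimorphism to be Poincar\'e's translation number.

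Let $z$ be the translation $s\mapsto s+1$ of $\R$. Let $\Lambda$ be the group of increasing piecewise linear homeomorphisms of $\R$ which commute with $z$, preserve $\Q$, and have rational slopes and breakpoints.

\begin{lem}\label{lem:main}
Let $p\colon H\to\Lambda$ be a surjective homomorphism, and let $t\in H$ satisfy $p(t)=z^{-1}$. Let $\phi$ be a quasi-cocycle for an isometric representation of $H$ on a reflexive Banach space. If $\phi$ is bounded on
\[S=\{h\in H: |p(h)(0)|\leq 1\},\]
then there is a $t$--invariant vector $\eta$ such that $\phi(t^n)=n\eta+O(1)$ for $n\in\Z$.
\end{lem}

The lemma excludes the square root growth of the usual cocycle on a tree. In our group, $t$ will be loxodromic, and the symmetries of the action will force $\eta=0$.

To obtain an action with enough symmetry, we build a homogeneous ultrametric space whose distances lie in a lattice-ordered group containing $\Lambda$. Such spaces admit inversions. The resulting M\"obius group $\G$ quasi-acts on a tree and has a Cartan decomposition. Homogeneous ultrametric spaces over distributive lattices were studied by Braunfeld \cite{braunfeld}, and valuations associated to lifts of circle homeomorphisms occur in the exceptional chain domains of Brungs--Dubrovin \cite{bd}.

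Finally, we pass to a finitely generated subgroup of $\G$. A commutator trick, familiar from work of Galvin \cite{galvin} and Calegari--Freedman \cite{cf}, stores a sequence of transformations in a single element $u$. Using the contraction mapping principle, we find an element $u$ which stores a factorization of every element of a group having $u$ itself among its generators. This gives bounded generation, which yields rigidity as in Shalom's work \cite{shalom}.

\subsection{Organization}

Section \ref{sec:background} contains background on hyperbolic actions, quasi-cocycles, and circle homeomorphisms. In Section \ref{sec:lemma} we prove Lemma \ref{lem:main} and a companion statement for $\SL_5(\Z)$. Sections \ref{sec:ultra} and \ref{sec:mobius} concern the ultrametric space and its M\"obius group, and do not depend on Section \ref{sec:lemma}. In Section \ref{sec:group} we construct $G$ and prove Theorems \ref{thm:main} and \ref{thm:poset}.

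\section{Background}\label{sec:background}

Throughout, $[g,h]=ghg^{-1}h^{-1}$. A permutation is \emph{supported in} a set if it fixes every point outside that set.

\subsection{Actions on hyperbolic spaces}\label{sec:actions}

Hyperbolic spaces are assumed to be geodesic, and actions on them are isometric. A \emph{quasi-tree} is a geodesic space quasi-isometric to a simplicial tree. Any geodesic space which embeds quasi-isometrically in a real tree is a quasi-tree. The poset $\mathcal H(G)$ of \cite{abo} consists of the cobounded actions of $G$ on hyperbolic spaces, up to coarsely equivariant quasi-isometry.

We use the following consequences of Gromov's classification of actions (see \cite[Section~4]{abo} and \cite[Section~3]{ccmt}). Suppose that $J$ acts on a hyperbolic space $Y$ with unbounded orbits.
\begin{itemize}
\item The limit set $L(J)\subset\partial Y$ is non-empty. The group $J$ fixes at most two points of $\partial Y$, and they lie in $L(J)$.
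\item If $J$ contains a loxodromic element, then either a subgroup of index at most two in $J$ has an unbounded quasimorphism, or the action is of \emph{general type}. In the second case $J$ has no finite orbit in $\partial Y$.
\end{itemize}

\subsection{Quasi-cocycles}

Let $\pi$ be a representation of a group $G$ by linear isometries of a Banach space $E$. A map $\phi\colon G\to E$ is a \emph{quasi-cocycle} if its \emph{defect}
\[\sup_{g,h\in G}\|\phi(gh)-\phi(g)-\pi(g)\phi(h)\|\]
is finite. Quasimorphisms are the quasi-cocycles for the trivial representation on $\R$. A quasi-cocycle which is bounded on two subsets is bounded on their product.

\begin{lem}\label{lem:linear}
Suppose that $\|\pi(g^k)\phi(g^n)-\phi(g^n)\|$ is bounded independently of $k,n\in\Z$. Then $\phi(g^n)=n\eta+O(1)$ for a $g$--invariant vector $\eta$.
\end{lem}

\begin{proof}
We have $\phi(g^{k+n})=\phi(g^k)+\phi(g^n)+O(1)$. Hence $\lim_j2^{-j}\phi(g^{2^jn})$ exists, is additive in $n$, and is uniformly close to $\phi(g^n)$. Write it as $n\eta$. Dividing the hypothesis for $k=1$ by $n$ and letting $n\to\infty$ gives $\pi(g)\eta=\eta$.
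\end{proof}

We need two results about Banach spaces. The first is the Ryll-Nardzewski theorem, which implies that a group of linear isometries of a reflexive space has a fixed vector in the closed convex hull of each orbit. The second is due to Oppenheim. For Hilbert spaces it is the classical property (T).

\begin{thm}[\cite{oppenheim}]\label{thm:opp}
Let $\pi$ be an isometric representation of $\Gamma=\SL_3(\Z)$ on a uniformly convex Banach space $E$, with subspace of invariant vectors $E^\Gamma$. There are a finite set $F\subset\Gamma$ and $\kappa>0$ such that $\max_{g\in F}\|\pi(g)\xi-\xi\|\geq\kappa\, d(\xi,E^\Gamma)$ for all $\xi\in E$.
\end{thm}

\subsection{Lifts of circle homeomorphisms}

Let $\HZ$ be the group of increasing homeomorphisms of $\R$ commuting with $z$. We denote its identity by $1$. It is a distributive lattice under the pointwise order, with $\vee$ and $\wedge$ given by pointwise maximum and minimum. Left and right multiplication preserve the order, and inversion reverses it. Write $a\ll b$ if $a(s)<b(s)$ for every $s$. Monotonicity and periodicity give
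\begin{equation}\label{eq:quasi}
|a(s)-s-a(0)|\leq 1
\end{equation}
for all $a$ and $s$, as well as the following fact, which we use constantly:
\begin{equation}\label{eq:gap}
\text{if $a(s)\geq b(s)$ for some $s$, then $z^{-1}b\ll a$.}
\end{equation}
Indeed, if $s\leq s'<s+1$, then $a(s')\geq b(s)=b(s+1)-1>b(s')-1$.

\begin{lem}\label{lem:delta}
There is a countable group $\Lambda\leq\Delta\leq\HZ$, closed under $\vee$ and $\wedge$, such that for $k\geq1$ every element of
\[\Delta_k=\{a\in\Delta:z^{-k}\leq a\leq z^k\}\]
is a product of $2k+1$ commutators of elements of $\Delta$.
\end{lem}

\begin{proof}
Suppose that $a\in\HZ$ has a fixed point. Then $a$ and $a^2$ have the same fixed set and move each complementary interval in the same direction. They are therefore conjugate in $\HZ$, and so $a$ is a commutator. An element with a fixed point can move a given point by any prescribed amount of size at most $1/2$. Thus if $|a(0)|\leq k$, we may multiply $a$ by $2k$ such elements to obtain an element fixing $0$. Hence $a$ is a product of $2k+1$ commutators in $\HZ$. Now start from $\Lambda$, adjoin maxima, minima, and the entries of the required commutators, pass to the generated group, and repeat countably many times.
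\end{proof}

We fix $\Delta$ for the rest of the paper. By \eqref{eq:quasi}, an element $a\in\Delta$ with $|a(0)|\leq1$ lies in $\Delta_2$. In particular, $\Delta=\br z\Delta_2$.

\section{Main lemma and unipotent matrices}\label{sec:lemma}

In this section we control quasi-cocycles along two kinds of cyclic subgroups.

\begin{proof}[Proof of Lemma \ref{lem:main}]
Let $\pi$ denote the representation. If $h\in S$, then $t^{-n}ht^n\in S$, since $z$ is central. Applying $\phi$ to the identity $ht^n=t^n(t^{-n}ht^n)$ gives a constant $C$ with
\[\|\pi(h)\phi(t^n)-\phi(t^n)\|\leq C\qquad(h\in S,\ n\in\Z).\]
Fix $n$ and put $\xi=\phi(t^n)$. By Lemma \ref{lem:linear}, it suffices to show that every element of $H$ moves $\xi$ by at most $11C$.

Let $H$ act on $\Q$ through $p$. The stabilizer of $0$ is contained in $S$, so by Ryll-Nardzewski it fixes a vector $\xi_0$ with $\|\xi_0-\xi\|\leq C$. We obtain an equivariant family $(\xi_s)_{s\in\Q}$ by setting $\xi_{h(0)}=\pi(h)\xi_0$. Note that
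\[\|\xi_s-\xi_{s'}\|\leq 3C\quad\text{when }|s-s'|\leq1.\]
For a finitely supported probability measure $\mu$ on $\Q$, write $\xi_\mu=\sum\mu(s)\xi_s$, and let $\mu+r$ be the translate of $\mu$ by $r$.

Let $\epsilon>0$. By reflexivity, there is an increasing sequence of rationals $s_i\in(0,1/3)$ such that $\xi_{s_i}$ converges weakly. The limit lies in the norm-closed convex hull of every tail. Hence there are measures $\mu,\nu$ supported in $(0,1/3)$, with the support of $\mu$ entirely to the left of the support of $\nu$, such that $\|\xi_\mu-\xi_\nu\|<\epsilon$.

For each $k$, the group $\Lambda$ can carry any increasing $k$--tuple of rationals in $(0,1)$ to any other. So both $(\mu,\nu+\frac23)$ and $(\mu+\frac13,\nu+\frac23)$ are in the orbit of the pair $(\mu,\nu)$. It follows that $\|\xi_\mu-\xi_{\mu+1/3}\|<2\epsilon$. Translating and summing, we find for $N\in\Z$ that
\[\|\xi_0-\xi_N\|\leq 6C+\|\xi_\mu-\xi_{\mu+N}\|\leq 6C+6|N|\epsilon.\]
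As $\epsilon$ was arbitrary, $\|\xi_0-\xi_N\|\leq6C$. Therefore $\|\xi_0-\xi_s\|\leq9C$ for all $s\in\Q$, and $\|\pi(h)\xi-\xi\|\leq11C$ for all $h\in H$.
\end{proof}

The next argument follows a method of Mimura \cite{mimura}. Let $e_{ij}(k)$ denote the usual elementary matrix.

\begin{lem}\label{lem:sl}
Let $\tau=e_{15}(1)$. For any isometric representation of $\SL_5(\Z)$ on a uniformly convex Banach space, every quasi-cocycle $\phi$ is bounded on $\br\tau$.
\end{lem}

\begin{proof}
Set $\ell(g)=\sup_n\|\pi(g)\phi(\tau^n)-\phi(\tau^n)\|$. This function is symmetric and subadditive. If $g$ commutes with $\tau$, then applying $\phi$ to $g\tau^n=\tau^ng$ shows that $\ell(g)<\infty$. This applies to $e_{12}(1)$, to $e_{35}(1)$, and to the copy $\Gamma$ of $\SL_3(\Z)$ on the indices $2,3,4$. By Theorem \ref{thm:opp}, the vectors $\phi(\tau^n)$ remain at bounded distance from the $\Gamma$--invariant vectors, so $\ell$ is bounded on $\Gamma$. Since
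\[\tau^k=\big[[e_{12}(1),e_{23}(k)],e_{35}(1)\big],\]
it is bounded on $\br\tau$. Lemma \ref{lem:linear} gives $\phi(\tau^n)=n\eta+O(1)$. Finally, $\tau^{k^2}=[e_{13}(1)^k,e_{35}(1)^k]$ implies that $\|\phi(\tau^{k^2})\|=O(k)$, so $\eta=0$.
\end{proof}

\section{Ultrametric spaces with values in $\Delta$}\label{sec:ultra}

\begin{defn}
A \emph{$\Delta$--space} is a set $Y$ with a symmetric function assigning $\rho(x,y)\in\Delta$ to each pair of distinct points, such that
\[\rho(x,y')\leq\rho(x,y)\vee\rho(y,y').\]
By convention, $\rho(x,x)$ is the constant function $-\infty$.
\end{defn}

Equivalently, when the three sides of a triangle are evaluated at any $s\in\R$, the largest value occurs at least twice. In particular,
\begin{equation}\label{eq:iso}
\rho(x,x')\ll\rho(x,y)\quad\text{implies}\quad\rho(x',y)=\rho(x,y).
\end{equation}
Topological terms will refer to the ordinary ultrametric $\exp(\rho(x,y)(0))$, whereas \emph{isometries} are required to preserve $\rho$ itself. By \eqref{eq:gap} and \eqref{eq:iso}, we have $\rho(x',y)=\rho(x,y)$ as soon as $\rho(x,x')(0)\leq\rho(x,y)(0)-1$. Thus $\rho$ is locally constant off the diagonal, and the completion of a $\Delta$--space is a $\Delta$--space.

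\subsection{Urysohn spaces}

A \emph{profile} on a subset $F\subset Y$ is a function $f\colon F\to\Delta$ such that adding to $F$ a new point at distance $f(x)$ from each $x\in F$ produces a $\Delta$--space. That is,
\[f(x)\leq f(y)\vee\rho(x,y)\quad\text{and}\quad\rho(x,y)\leq f(x)\vee f(y)\]
for $x,y\in F$. If $F$ is finite and non-empty, then evaluating at each $s\in\R$ shows that $f$ extends to a profile on all of $Y$ by
\begin{equation}\label{eq:ext}
f(y)=\bigwedge_{x\in F}\big(f(x)\vee\rho(x,y)\big).
\end{equation}
We call a non-empty $\Delta$--space \emph{Urysohn} if it is complete and separable and every profile on a finite subset has the form $\rho(y,\cdot)$ for some point $y$. We construct such spaces by an equivariant version of Kat\v etov's method \cite{katetov}.

\begin{lem}\label{lem:exist}
Let $A$ be a countable group. There is a Urysohn $\Delta$--space $U$, with a point $o$ and an isometric action of $A$, such that $\rho(x,gx)\leq1$ for all $x\in U$ and $g\in A$, and $\rho(o,go)=1$ for all non-trivial $g\in A$.
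\end{lem}

\begin{proof}
Begin with the set $A$, with all distances equal to $1$, and let $o$ be the identity. Suppose that $Y$ is a countable $\Delta$--space on which $A$ acts with all displacements at most $1$. Let $f$ be a profile on a non-empty finite set $F\subset Y$, extended to $Y$ by \eqref{eq:ext}. We enlarge $Y$ so as to realize $f$.

Add points $x_g$, $g\in A$, with $\rho(x_g,y)=f(g^{-1}y)$. For $g\neq h$, set
\[\rho(x_g,x_h)=1\wedge e(g,h),\qquad e(g,h)=\inf_{y\in Y}\big(\rho(x_g,y)\vee\rho(x_h,y)\big),\]
where the infimum is pointwise. By \eqref{eq:ext}, the infimum is unchanged if $y$ is restricted to $gF$, so $e(g,h)\in\Delta$. For any $y,y'\in Y$ we have
\[\rho(x_g,y)\leq\rho(x_g,y')\vee\rho(x_h,y')\vee\rho(x_h,y),\]
and hence $\rho(x_g,y)\leq e(g,h)\vee\rho(x_h,y)$. Also $\rho(x_g,y)\leq1\vee\rho(x_h,y)$, because $\rho(g^{-1}y,h^{-1}y)\leq1$. Together with the definition of $e$, these give the inequalities for triangles with two new vertices. The first of them also gives $e(g,k)\leq e(g,h)\vee e(h,k)$, which handles triangles with three new vertices. The action extends by $gx_h=x_{gh}$, and displacements are still at most $1$.

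Since $\Delta$ is countable, iterating this step produces a countable space in which all profiles on finite sets are realized. Let $U$ be its completion. To realize a profile on a finite subset of $U$, move the points of the subset slightly into the countable space and apply \eqref{eq:iso}.
\end{proof}

The usual back-and-forth argument on countable dense subsets shows that an isometry between finite subsets of two Urysohn $\Delta$--spaces extends to an isometry of one space onto the other. We refer to this as \emph{homogeneity}. As for the classical Urysohn space \cite{cv}, one may also control displacement.

\begin{lem}\label{lem:control}
Let $Y$ be a Urysohn $\Delta$--space and $c\in\Delta$. Let $j\colon F\to Y$ be an isometric embedding of a non-empty finite subset, with $\rho(x,jx)\leq c$ for all $x\in F$. For each $y\in Y\setminus F$, the map $j$ extends isometrically to $F\cup\{y\}$ with $\rho(y,jy)\leq c$.
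\end{lem}

\begin{proof}
We must realize the profile $f(jx)=\rho(y,x)$ on $jF$ by a point within $c$ of $y$. If $y=jx$ for some $x\in F$, then $f(y)=\rho(jx,x)\leq c$, and any realization works. Otherwise, extend $f$ to $y$ by \eqref{eq:ext}, and then replace $f(y)$ by $c\wedge f(y)$. For $x\in F$ we have
\[f(jx)\leq c\vee\rho(y,jx)\quad\text{and}\quad\rho(y,jx)\leq c\vee f(jx).\]
By distributivity, the modified function is still a profile, and we let $jy$ realize it.
\end{proof}

\subsection{Inversion}

Let $Y$ be a $\Delta$--space with a basepoint $o$, and write $|x|=\rho(x,o)$. The \emph{inversion of $Y$ at $o$} is the set $(Y\setminus\{o\})\cup\{\infty\}$ with
\[\rho'(x,y)=|x|^{-1}\rho(x,y)|y|^{-1},\qquad\rho'(x,\infty)=\rho'(\infty,x)=|x|^{-1}.\]
Although $\Delta$ is not commutative, this behaves just like the classical formula.

\begin{lem}\label{lem:inversion}
The inversion of a $\Delta$--space is a $\Delta$--space. If $Y$ is Urysohn, then so is its inversion.
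\end{lem}

\begin{proof}
Let $x,y\in Y\setminus\{o\}$ be distinct, and put $a=|x|$, $b=|y|$, $c=\rho(x,y)$, and $m=a\vee b\vee c$. At each $s$, at least two of $a,b,c$ agree with $m$. So $a_0=m^{-1}a$, $b_0=m^{-1}b$, and $c_0=m^{-1}c$ have disjoint supports and commute. Hence
\[\rho'(x,y)=a^{-1}cb^{-1}=a_0^{-1}c_0b_0^{-1}m^{-1}\]
is symmetric in $x$ and $y$. The sides of the triangle $x,y,\infty$ are obtained from $a,b,c$ by multiplying by $a^{-1}$ on the left and $b^{-1}$ on the right. Thus the inequalities hold for all triangles with a vertex at $\infty$.

Now let $x,y,y'\in Y\setminus\{o\}$ be distinct, and suppose that $\rho'(x,y)(s)\leq r$ and $\rho'(y,y')(s)\leq r$. We show that $\rho'(x,y')(s)\leq r$. Put $s_x=|x|^{-1}(s)$, and similarly for $y$ and $y'$. If $s_x\leq r$, then the triangles through $\infty$ give in turn $s_y\leq r$, $s_{y'}\leq r$, and the desired inequality. If $s_x>r$, they give $s_x=s_y=s_{y'}$, and our assumptions become
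\[\rho(x,y)(s_x)\leq|x|(r),\qquad\rho(y,y')(s_x)\leq|y|(r).\]
Since $\rho(x,y)(r)<\rho(x,y)(s_x)\leq|x|(r)$, we have $|y|(r)=|x|(r)$. Therefore $\rho(x,y')(s_x)\leq|x|(r)$, which says that $\rho'(x,y')(s)\leq r$.

Suppose that $Y$ is Urysohn. The two topologies agree on $Y\setminus\{o\}$, so the inversion is separable. A $\rho'$--Cauchy sequence $(x_n)$ either converges to $\infty$, or has $|x_n|$ eventually constant and then converges in $Y\setminus\{o\}$. Finally, inverting $\rho'$ at $\infty$ recovers $\rho$, with $o$ as the added point. Given a finite profile for $\rho'$, we may assume by \eqref{eq:ext} that its domain contains $\infty$. Invert the corresponding one-point extension at $\infty$, realize the resulting profile in $Y$, and invert back.
\end{proof}

\section{The M\"obius group}\label{sec:mobius}

Fix a countable group $A$ and a space $(U,o)$ as in Lemma \ref{lem:exist}. Let $P=U\cup\{\infty\}$, and put
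\[|x|=\rho(x,o),\qquad\br x=|x|\vee1,\qquad B_n=\{x\in U:|x|\leq z^n\}.\]
By \eqref{eq:ext}, we may add a point to $U$ at distance $\br x$ from each $x$. Inverting at that point makes $P$ a $\Delta$--space, with distance
\[\sigma(x,y)=\br x^{-1}\rho(x,y)\br y^{-1},\qquad\sigma(x,\infty)=\br x^{-1}.\]
We have $\sigma\leq1$ and $\sigma(o,\infty)=1$, and $\sigma=\rho$ on $B_0$.

\begin{defn}
The \emph{M\"obius group} $\G$ consists of the permutations $g$ of $P$ for which there are functions $\alpha,\beta\colon P\to\Delta$ with
\[\sigma(gx,gy)=\alpha(x)\sigma(x,y)\beta(y)\quad\text{for all }x\neq y.\]
\end{defn}

A permutation $g$ of $U$ is a \emph{similarity of type $(a,b)$}, where $a,b\in\Delta$, if $\rho(gx,gy)=a\rho(x,y)b$ for all $x\neq y$. We extend it to $P$ by fixing $\infty$. Types multiply by the rule $(a,b)(a',b')=(aa',b'b)$, and the types $(a,b)$ and $(az,bz^{-1})$ impose the same condition.

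The stabilizer of $\infty$ in $\G$ is exactly the group of similarities. To see this, note that the definition of $\G$ is unchanged if we replace $\sigma$ by $\rho$, extended by the convention $\rho(x,\infty)=\rho(\infty,x)=1$. If $g$ fixes $\infty$, then the equations involving $\infty$ say precisely that $\alpha=\beta(\infty)^{-1}$ and $\beta=\alpha(\infty)^{-1}$ on $U$.

Since $(U,a\rho b)$ is Urysohn, homogeneity provides a similarity of each type which fixes $o$. We fix one of type $(z^{-1},1)$ and call it $t$. Thus $tB_n=B_{n-1}$. By Lemma \ref{lem:inversion} and homogeneity, there is also a permutation $w$ of $P$ which exchanges $o$ and $\infty$ and satisfies
\begin{equation}\label{eq:w}
|wx|=|x|^{-1},\qquad\rho(wx,wy)=|x|^{-1}\rho(x,y)|y|^{-1}
\end{equation}
for distinct $x,y\in U\setminus\{o\}$. The same formulas hold for $w^{-1}$. From $\br{wx}=|x|^{-1}\br x=\br x|x|^{-1}$ we see that $w$ preserves $\sigma$, so $w\in\G$. It follows from \eqref{eq:w} that $wtw^{-1}$ is a similarity of type $(z,1)$ fixing $o$.

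\subsection{A Cartan decomposition}

We will use three kinds of groups of isometries of $(U,\rho)$:
\begin{itemize}
\item $R$, the isometries supported in $B_1$;
\item $M$, the isometries fixing $o$;
\item $Q_n$, the isometries $q$ with $\rho(x,qx)\leq z^n$ for all $x\in U$.
\end{itemize}
We have $tRt^{-1}\leq R$, $Q_n=t^{-n}Q_0t^n$, and $wMw^{-1}=M$. A back-and-forth argument using Lemma \ref{lem:control} shows that $Q_n$ acts transitively on $B_n$.

Every $q\in Q_0$ preserves $B_1$. Let $\bar q$ agree with $q$ on $B_1$ and with the identity elsewhere. If $x\in B_1$ and $y\in U\setminus B_1$, then $1\ll\rho(x,y)$ by \eqref{eq:gap}, so $\rho(qx,y)=\rho(x,y)$ by \eqref{eq:iso}. Thus $q\mapsto\bar q$ is a homomorphism $Q_0\to R$.

Let $\Sigma=R\cup\{t^{\pm1},w^{\pm1}\}$. We call a subset of $\G$ \emph{short} if it lies in $\Sigma^m$ for some $m$.

\begin{prop}\label{prop:cartan}
The following hold.
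\begin{enumerate}[(a)]
\item The set $D$ of similarities which fix $o$ and have a type in $\Delta_2\times\Delta_2$ is short.
\item $\G=\Sigma^m\br t\Sigma^m$ for some $m$.
\item Each of $t$ and $w$ is a product of elements $grg^{-1}$ with $r\in R$ and $g\in\br{t,w}$.
\end{enumerate}
\end{prop}

The proof depends on cutting isometries into pieces.

\begin{lem}\label{lem:cut}
We have $Q_0\subset R\,w^{-1}Rw$ and $M\subset Q_1\,w^{-1}Q_0w$. In particular, $M$ and each $Q_n$ are short.
\end{lem}

We first deduce the proposition from the lemma.

\begin{proof}[Proof of Proposition \ref{prop:cartan} using Lemma \ref{lem:cut}]
(a) Let $d\in\Delta_4$, and choose $y\in U$ with $|y|=d$. Both $y$ and $wy$ lie in $B_4$, so there are $q,q'\in Q_4$ with $qo=y$ and $q'wy=o$. The element $g=wq'wqw^{-1}$ fixes $\infty$ and is therefore a similarity. We claim that it has type $(d,d)$.

Take distinct $x,x'\in U\setminus\{o\}$ with $|x|^{-1},|x'|^{-1}\ll d$. By \eqref{eq:iso}, their images under $qw^{-1}$ are at distance $d$ from $o$. So by \eqref{eq:w}, their images under $q'wqw^{-1}$ are at distances $d^{-1}|x|^{-1}d^{-1}$ and $d^{-1}|x'|^{-1}d^{-1}$ from $o$, and at distance
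\[d^{-1}|x|^{-1}\rho(x,x')|x'|^{-1}d^{-1}\]
from each other. Applying \eqref{eq:w} once more gives $\rho(gx,gx')=d\rho(x,x')d$. Every element of $\Delta$ occurs as $\rho(x,x')$ for such a pair, so the claim follows. Moreover, $|go|=|wq'o|=d$. Choose $q''\in Q_4$ with $q''go=o$. Then
\begin{equation}\label{eq:h}
h_d=q''wq'wqw^{-1}
\end{equation}
fixes $o$ and has type $(d,d)$, and the set $\{h_d:d\in\Delta_4\}$ is short.

Every commutator in $\Delta$ has the form $[c,c']$ with $c,c'\in\Delta_2$, and $h_ch_{c'}h_{c'c}^{-1}$ has type $([c,c'],1)$. If $a,b\in\Delta_2$, then $(a,b)=(ab^{-1},1)(b,b)$, and $ab^{-1}$ is a product of nine commutators by Lemma \ref{lem:delta}. Hence some product of $28$ elements $h_d^{\pm1}$ has type $(a,b)$. Any other similarity of this type which fixes $o$ differs from it by an element of $M$. This proves (a).

(b) Call a pair $(x,y)$ in $P$ \emph{far} if $\sigma(x,y)(0)=0$. We claim that each far pair is carried to $(\infty,o)$ by an element of the short set $Q_1wQ_1\{1,w\}$. After applying $w$ if necessary, we may assume by \eqref{eq:gap} that $x\in B_1$. Choose $q\in Q_1$ with $qx=o$. Either $y=\infty$, or
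\[|qy|=\rho(x,y)\geq\sigma(x,y)\geq z^{-1}.\]
In both cases $wqx=\infty$ and $wqy\in B_1$. An element of $Q_1$ now moves $wqy$ to $o$, proving the claim.

Let $g\in\G$. The conditions ``$(x,y)$ is not far'' and ``$(gx,gy)$ is not far'' define two equivalence relations on $P$, each with more than one class. Two such relations cannot cover $P\times P$, so there is a far pair whose image under $g$ is far. By the claim, multiplying $g$ on both sides by elements of a fixed short set yields an element fixing $\infty$ and $o$. Such an element lies in $\br tD$, and (b) follows from (a).

(c) The elements $grg^{-1}$ generate a normal subgroup $N$ of $\br\Sigma=\G$. By Lemma \ref{lem:cut}, it contains $M$ and every $Q_n$. By \eqref{eq:h}, each $h_d$ is congruent to $w$ modulo $N$. Since $h_1\in M$, we get $w\in N$, and so $h_d\in N$ for all $d\in\Delta_4$. The proof of (a) now shows that $D\subset N$, and in particular $t\in N$.
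\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cut}]
If $q\in Q_0$, then $\bar q^{-1}q$ is an element of $M$ which fixes $B_1$ pointwise. Its conjugate by $w$ is an isometry supported in $w(U\setminus B_1)$, and this set lies in $B_0$ by \eqref{eq:gap}. This gives the first inclusion.

Let $k\in M$, and let $\rho'$ be the inversion of $\rho$ at $o$. We construct $j\in M$ such that
\begin{equation}\label{eq:both}
\rho(x,jx)\leq z\quad\text{and}\quad\rho'(kx,jx)\leq1\qquad(x\neq o).
\end{equation}
Then $j\in Q_1$ and $wj^{-1}kw^{-1}\in Q_0$, which gives the second inclusion.

Suppose that $j$ has been defined on a finite set $F\ni o$, so that it is isometric, fixes $o$, and satisfies \eqref{eq:both}. Let $y\in U\setminus F$. Any isometric extension has $|jy|=|y|$. If $|y|\leq z$, then the first condition at $y$ is automatic. We obtain the second by applying Lemma \ref{lem:control} in the inverted space to the map $k^{-1}j$ on $(F\setminus\{o\})\cup\{\infty\}$. Here we use that preserving $\rho$ and fixing $o$ is equivalent to preserving $\rho'$ and fixing $\infty$. If $|y|\not\leq z$, then $|y|^{-1}\leq1$ by \eqref{eq:gap}. Now the second condition is automatic, and we obtain the first by applying Lemma \ref{lem:control} in $U$.

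The map $j^{-1}$ satisfies \eqref{eq:both} with $k^{-1}$ in place of $k$, so we can also add any point to the image of $j$. Going back and forth along a countable dense set and extending by continuity completes the proof.
\end{proof}

\subsection{Small perturbations}

For $d\geq0$, let $K_d\leq\G$ be the group of isometries $k$ of $(P,\sigma)$ with $\sigma(x,kx)\leq z^{-d}$ for all $x$. An element of $Q_0$ preserves $\br\cdot$, and $1\leq\br x\leq z$ on $B_1$. Therefore
\begin{equation}\label{eq:compare}
Q_{-d}\subset K_d\quad\text{and}\quad R\cap K_d\subset Q_{2-d}.
\end{equation}
For an integer $L\geq0$, say that $g\in\G$ is \emph{$L$--bilipschitz} if
\[z^{-L}\sigma(x,y)\leq\sigma(gx,gy)\leq z^L\sigma(x,y)\quad\text{for all }x\neq y.\]
Every element of $R$ is $2$--bilipschitz.

\begin{lem}\label{lem:conj}
Every $g\in\G$ is $L$--bilipschitz for some $L$. If $g$ is $L$--bilipschitz, then $gK_{d+2L+1}g^{-1}\subset K_d$ for all $d\geq0$.
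\end{lem}

\begin{proof}
Let $\alpha,\beta$ be as in the definition of $\G$. For each $x\in P$, there is $y\in\{o,\infty\}$ with $\sigma(x,y)(0)=0$, and thus $z^{-1}\ll\sigma(x,y)$. Then
\begin{equation}\label{eq:alpha}
\alpha(x)=\sigma(gx,gy)\beta(y)^{-1}\sigma(x,y)^{-1}\leq\beta(y)^{-1}z.
\end{equation}
So $\alpha$ is bounded above by a power of $z$, and likewise so is $\beta$. Applying this to both $g$ and $g^{-1}$ proves the first assertion.

Suppose that $\sigma(x,x')\leq z^{-2L-1}$, and choose $y$ as above. Then $\sigma(x,x')\ll\sigma(x,y)$ and $\sigma(gx,gx')\leq z^{-L-1}\ll\sigma(gx,gy)$. By \eqref{eq:iso} and the equality in \eqref{eq:alpha}, we have $\alpha(x')=\alpha(x)$. Similarly $\beta(x')=\beta(x)$. Consequently, for $k\in K_{d+2L+1}$ and all $x_1,x_2\in P$,
\[\sigma(gkx_1,gkx_2)=\sigma(gx_1,gx_2)\quad\text{and}\quad\sigma(gx_1,gkx_1)\leq z^{-d}.\qedhere\]
\end{proof}

\begin{lem}\label{lem:split}
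There are homomorphisms $k\mapsto k^+$ and $k\mapsto k^-$ from $K_2$ to $R$ such that $k=k^+w^{-1}k^-w$. For $d\geq2$, both carry $K_d$ into $Q_{2-d}$.
\end{lem}

\begin{proof}
We have $B_0=\{x:\sigma(x,\infty)=1\}$. By \eqref{eq:iso}, any point at $\sigma$--distance at most $z^{-1}$ from a point of $B_0$ lies in $B_0$. So $K_2$ preserves $B_0$, and $z^{-2}\ll\sigma(x,y)$ whenever $x\in B_0$ and $y\notin B_0$. It follows from \eqref{eq:iso} that any $k\in K_d$ factors uniquely as $k_1k_2$, where $k_1,k_2\in K_d$ are supported in $B_0$ and $P\setminus B_0$, respectively.

Set $k^+=k_1$ and $k^-=wk_2w^{-1}$. These lie in $K_d$ and fix $\infty$, so they preserve $\br\cdot$ and hence $\rho$. By \eqref{eq:gap} we have $w(P\setminus B_0)\subset B_1$, so both lie in $R$. Now apply \eqref{eq:compare}.
\end{proof}

\subsection{The quasi-tree}

\begin{prop}\label{prop:tree}
Let $G\leq\G$ contain $t$, and put $\Sigma_G=\Sigma\cap G$. If $G=\Sigma_G^m\br t\Sigma_G^m$ for some $m$, then the Cayley graph of $G$ with respect to $\Sigma_G$ is a quasi-tree on which $t$ is loxodromic.
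\end{prop}

\begin{proof}
Put $\gamma(x,y)=-\sigma(x,y)(0)\geq0$. Form a rooted real tree $T$ by taking a ray for each $x\in P$ and identifying the rays of $x$ and $y$ along initial segments of length $\gamma(x,y)$. For $v\in T$, let $\gamma_v(x,y)$ be the distance from $v$ to the line with ends $x$ and $y$. At the root this function is $\gamma$. In general $\gamma_v-\gamma$ has the form $f(x)+f(y)$, where $2f(x)$ is the value at $v$ of the Busemann function of $x$ normalized at the root.

Consider the space of real functions on pairs of distinct points of $P$, with the (possibly infinite) supremum distance. The group $\G$ acts on it isometrically. The map $v\mapsto\gamma_v$ is an isometric embedding of $T$. Indeed, it is clearly $1$--Lipschitz. Every point of $T$ lies on a line with ends in $P$, so given $v\neq v'$ there is $x\in P$ such that the ray from $v$ to $x$ passes through $v'$. Since $P$ has no isolated points, we may take $y\neq x$ so close to $x$ that $\gamma_v(x,y)-\gamma_{v'}(x,y)=d(v,v')$.

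We claim that every translate $\gamma'=g\gamma$ is within $12$ of this copy of $T$. The function $\gamma$ vanishes on all pairs from $\{o,\infty,x\}$ if $|x|=1$. Hence there are $x_1,x_2,x_3$ with $\gamma'(x_i,x_j)=0$ for $i\neq j$. Let $v\in T$ be their median. By \eqref{eq:quasi}, the definition of $\G$, and the symmetry of $\gamma$ and $\gamma'$, there is $e\colon P\to\R$ with
\[|\gamma'(x,y)-\gamma_v(x,y)-e(x)-e(y)|\leq2\qquad(x\neq y).\]
Both $\gamma'$ and $\gamma_v$ vanish on the pairs $(x_i,x_j)$, so $|e(x_i)|\leq3$ for each $i$. For any other $x$, each of $\gamma'(x,x_i)$ and $\gamma_v(x,x_i)$ vanishes for at least two indices $i$. They therefore vanish for a common index, so $|e(x)|\leq5$. Thus $\|\gamma'-\gamma_v\|_\infty\leq12$, as claimed.

The elements of $\Sigma$ are uniformly bilipschitz, so they move $\gamma$ a bounded distance. Evaluating on a pair in $B_0$ shows that $\|\gamma-t^n\gamma\|_\infty\geq|n|$. Hence if $g\in\Sigma_G^mt^n\Sigma_G^m$, then the word length of $g$ is at most $|n|+2m$, while $\|\gamma-g\gamma\|_\infty\geq|n|-O(1)$. So $g\mapsto g\gamma$ is a quasi-isometric embedding of the Cayley graph into a bounded neighborhood of $T$, and $t$ is loxodromic.
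\end{proof}

\section{A finitely generated subgroup}\label{sec:group}

Let $A$ be the direct product of $\SL_5(\Z)$ with the countable group that we wish to embed, and let $\tau\in A$ be the matrix from Lemma \ref{lem:sl}. The action in Lemma \ref{lem:exist} embeds $A$ in $Q_0$. Composing with $q\mapsto\bar q$, we regard $A$ as a subgroup of $R$. The sets $\tau^iB_{-1}$, $i\in\Z$, are pairwise disjoint subsets of $B_0$. For $u\in R$ and $i\geq0$, define
\[u_i=[\tau^{-i}u\tau^i,\ t^2\tau t^{-2}].\]

\begin{prop}\label{prop:fixed}
For each countable set $C\subset R$, there are $u\in R$ and $m\geq1$ with the following properties.
\begin{enumerate}[(a)]
\item Every element of $C$ has the form $t^{-4}u_it^4$.
\item The group $G=\br{t,w,\tau,u}$ is equal to $\Omega^m\br t\Omega^m$, where $\Omega$ consists of $1$, $t^{\pm1}$, $w^{\pm1}$, and those elements $t^{-N}u_it^N$, with $N,i\geq0$, which lie in $R$.
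\end{enumerate}
\end{prop}

We postpone the proof and first derive our main results.

\subsection{Proofs of the theorems}

Let $H$ be the group generated by $t$, by $wtw^{-1}$, and by one similarity of type $(a,1)$ fixing $o$ for each $a\in\Lambda$. It is countable. Sending an element of type $(a,1)$ to $a$ defines a surjection $p\colon H\to\Lambda$ with $p(t)=z^{-1}$. Let $S\subset H$ be as in Lemma \ref{lem:main}. Then $H=\br tS$, and $S\subset\Sigma^k$ for some $k$ by Proposition \ref{prop:cartan}(a). Let $F\subset R$ be a finite set containing the elements $r$ needed to express $t$ and $w$ in Proposition \ref{prop:cartan}(c).

Choose a countable set $C\subset R$ such that:
\begin{enumerate}[(C1)]
\item $A\subset C$;
\item $S\subset(C\cup\{t^{\pm1},w^{\pm1}\})^k$;
\item $t^nFt^{-n}\subset C$ for all $n\geq0$;
\item the closure of $Co$ contains $B_0$.
\end{enumerate}
The last condition can be met because $B_0$ is separable and the elements $\bar q$, $q\in Q_0$, act transitively on it. Let $G$ be the group provided by Proposition \ref{prop:fixed}, and let $X$ be its Cayley graph with respect to $\Sigma_G=\Sigma\cap G$. Note that $G$ contains $C$, and hence $A$ and $H$. Put $J=R\cap G$.

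\begin{proof}[Proof of Theorem \ref{thm:main} using Proposition \ref{prop:fixed}]
Each element of $\Omega$ is a product of a bounded number of powers of $t,w,\tau,u$, so $G$ is a product of finitely many cyclic subgroups.

We next show that $G$ is simple. Let $N$ be a non-trivial normal subgroup. By (C4) and the equality $t^{-n}B_0=B_n$, the orbit $Go$ is dense in $P$. Elements of $\G$ are continuous by Lemma \ref{lem:conj}, so some element of $N$ moves a point of $Go$. By normality, some element of $N$ moves $o$, and hence moves $B_{-n}$ off itself for large $n$. Conjugating by a power of $t$, we find $g\in N$ with $gB_1\cap B_1=\emptyset$. For $r,r'\in J$ we then have Higman's identity
\[[r,r']=[[r,g],r']\in N.\]
In particular, $N$ contains every $u_i$. It therefore contains $F$, and so it contains $t$ and $w$. Thus $\Omega\subset N$ and $N=G$.

Now let $\phi$ be a quasi-cocycle for an isometric representation $\pi$ of $G$ on a uniformly convex space. By Lemma \ref{lem:sl}, it is bounded on $\br\tau$, and therefore on $\{u_i:i\geq0\}$. By Proposition \ref{prop:fixed}(a) it is bounded on $C$, and by (C2) it is bounded on $S$. Uniformly convex spaces are reflexive, so Lemma \ref{lem:main} gives a $t$--invariant vector $\eta$ with
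\[\phi(t^n)=n\eta+O(1)\qquad(n\in\Z).\]

We claim that $\eta=0$. Let $r\in F$ and $n\geq0$. Applying $\phi$ to the identity $rt^{-n}=t^{-n}(t^nrt^{-n})$ and using (C3), we obtain $-n\pi(r)\eta=-n\eta+O(1)$. So $\pi(r)\eta=\eta$. Next, the element $h_n=t^nwt^nw^{-1}$ lies in $\ker p\subset S$. Applying $\phi$ to $wt^n=t^{-n}h_nw$ gives $n\pi(w)\eta=-n\eta+O(1)$, so $\pi(w)\eta=-\eta$. In particular, each element of $\br{t,w}$ sends $\eta$ to $\pm\eta$. But $w$ is a product of conjugates of elements of $F$ by elements of $\br{t,w}$, and each of these conjugates fixes $\eta$. Hence also $\pi(w)\eta=\eta$, which proves the claim.

Thus $\phi$ is bounded on $\br t$. It follows that $\phi$ is bounded on $\Omega$, and therefore on $G=\Omega^m\br t\Omega^m$.

Finally, $\Omega\subset\Sigma_G$, so Proposition \ref{prop:tree} shows that $X$ is a quasi-tree on which $t$ is loxodromic. The group $G$ has no subgroup of index two and no unbounded quasimorphism. By Section \ref{sec:actions}, the action is of general type.
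\end{proof}

For the second theorem we propagate fixed points at infinity between commuting conjugates. Abbott--Rasmussen use this technique for mapping class groups in \cite[Section~4.2]{ar}; see also \cite{bfg}.

\begin{proof}[Proof of Theorem \ref{thm:poset}]
Let $G$ act on a hyperbolic space $Y$ with a loxodromic element. As above, the action is of general type. We first show that $J$ has bounded orbits.

Suppose not. The conjugates $J_1=t^2Jt^{-2}$ and $J_2=wJ_1w^{-1}$ are supported in the disjoint sets $B_{-1}$ and $wB_{-1}$, so they commute. An element of $J_2$ moves all points of a $J_1$--orbit in $Y$ by the same distance, and hence fixes $L(J_1)$ pointwise. By Section \ref{sec:actions}, the set $L(J_1)$ has one or two points and is contained in $L(J_2)$. By symmetry, $L(J_1)=L(J_2)$. Since $tJt^{-1}\leq J$, we have
\[L(J_1)=t^2L(J)\subset tL(J)\subset L(J).\]
These are finite sets of the same size, so they coincide. Thus $L(J)$ is invariant under $t$, $w$, and $J$, which generate $G$. This is impossible for an action of general type.

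Fix $y\in Y$. We have shown that $\Sigma_Gy$ is bounded. So for $g\in\Omega^mt^n\Omega^m$ we have
\[d_Y(y,gy)=d_Y(y,t^ny)+O(1)\quad\text{and}\quad d_X(1,g)=d_X(1,t^n)+O(1).\]
Recall that $t$ is loxodromic on $X$. If it were not loxodromic on $Y$, then $d_Y(y,gy)$ would be bounded by a sublinear function of $d_X(1,g)$, and no element would be loxodromic on $Y$. Hence $t$ is loxodromic on both spaces, and the displayed equalities show that $g\mapsto gy$ is a quasi-isometric embedding. The description of $\mathcal H(G)$ follows, because a cobounded action on an unbounded hyperbolic space has a loxodromic element \cite[Section~4]{abo}.
\end{proof}

\subsection{Construction of the last generator}

\begin{proof}[Proof of Proposition \ref{prop:fixed}]
For $r,r'\in R$ and $d\in\Z$, write $r\equiv_dr'$ if $\rho(rx,r'x)\leq z^{-d}$ for all $x\in U$. This always holds when $d\leq-1$. Define the distance between distinct $r$ and $r'$ to be $2^{-d}$, where $d$ is maximal with $r\equiv_dr'$. This metric is invariant under inversion. Since $U$ is complete, a Cauchy sequence in $R$ and its sequence of inverses both converge uniformly. So $R$ is complete. We will find $u$ as the fixed point of a contraction of $R$.

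\medskip
\noindent\underline{Step 1: storing a sequence.}
Put $v=t^2\tau t^{-2}$. This element is supported in $B_{-1}$, and the sets $v^lB_{-3}$ are pairwise disjoint subsets of $B_{-1}$. Hence the sets $\tau^iv^lB_{-3}$ are pairwise disjoint subsets of $B_0$. Given isometries $f_0,f_1,\ldots$ of $U$ supported in $B_{-3}$, we may therefore form the permutation
\begin{equation}\label{eq:store}
f=\prod_{i,l\geq0}\tau^iv^lf_iv^{-l}\tau^{-i}.
\end{equation}
On any two points it agrees with a finite subproduct, so $f\in R$. The map $\tau^{-i}f\tau^i$ preserves $B_{-1}$ and agrees there with $\prod_{l\geq0}v^lf_iv^{-l}$. It follows that
\begin{equation}\label{eq:read}
[\tau^{-i}f\tau^i,v]=\Big(\prod_{l\geq0}v^lf_iv^{-l}\Big)\Big(\prod_{l\geq1}v^lf_iv^{-l}\Big)^{-1}=f_i.
\end{equation}
If two sequences satisfy $f_i\equiv_df_i'$ for all $i$, then the resulting elements satisfy $f\equiv_df'$.

\medskip
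\noindent\underline{Step 2: factoring words continuously.}
List all words in $t^{\pm1},w^{\pm1},\tau^{\pm1}$ and one further letter and its inverse as $W_1,W_2,\ldots$. For $u\in R$, let $W_n(u)\in\G$ be the result of substituting $u$ for that letter. Replacing the occurrences of $u$ by $u'$ one at a time expresses $W_n(u)^{-1}W_n(u')$ as a product of conjugates of $(u^{-1}u')^{\pm1}$. The conjugating elements are products of elements of $\Sigma$ of length at most that of $W_n$. They are thus bilipschitz with a constant depending only on $n$. By \eqref{eq:compare} and Lemma \ref{lem:conj}, there is $L_n\geq0$ such that, for all $u,u'\in R$ and $d\geq0$,
\begin{equation}\label{eq:cont}
u\equiv_{d+L_n}u'\quad\text{implies}\quad W_n(u)^{-1}W_n(u')\in K_d.
\end{equation}

Let $m_0$ be the constant of Proposition \ref{prop:cartan}(b). For each $n$ and each class of the equivalence relation $\equiv_{L_n+2}$, choose a representative $\hat u$ and an expression of $W_n(\hat u)$ as an element of $\Sigma^{m_0}\br t\Sigma^{m_0}$. For $u$ in this class, define $r_{n,j}(u)\in R$ for $1\leq j\leq2m_0+2$ as follows. The first $2m_0$ are the letters from $R$ in the chosen expression, padded with copies of the identity. The last two are the elements $k^+$ and $k^-$ of Lemma \ref{lem:split}, where
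\[k=W_n(\hat u)^{-1}W_n(u)\in K_2.\]
Since $W_n(u)=W_n(\hat u)k^+w^{-1}k^-w$, we have
\begin{equation}\label{eq:factor}
W_n(u)\in\Omega_n(u)^m\br t\,\Omega_n(u)^m,
\end{equation}
where $m=m_0+4$ and $\Omega_n(u)$ consists of $1,t^{\pm1},w^{\pm1}$ and the elements $r_{n,j}(u)$.

We claim that, for every $d\in\Z$,
\begin{equation}\label{eq:lip}
u\equiv_du'\quad\text{implies}\quad r_{n,j}(u)\equiv_{d-L_n-2}r_{n,j}(u').
\end{equation}
If $d<L_n+2$, the conclusion holds for any two elements of $R$. Otherwise $u$ and $u'$ have the same representative, so the first $2m_0$ elements agree. The corresponding elements $k$ and $k'$ satisfy $k^{-1}k'\in K_{d-L_n}$ by \eqref{eq:cont}, and Lemma \ref{lem:split} gives the claim for the last two.

\medskip
\noindent\underline{Step 3: the contraction.}
Fix a bijection between the non-negative integers and the disjoint union of $C$ with the set of pairs $(n,j)$. For $u\in R$, put
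\[f_i(u)=\begin{cases}t^4\,c\,t^{-4}&\text{if $i$ corresponds to $c\in C$,}\\ t^{L_n+4}\,r_{n,j}(u)\,t^{-L_n-4}&\text{if $i$ corresponds to $(n,j)$.}\end{cases}\]
Each $f_i(u)$ is an isometry supported in $B_{-3}$. Let $\Phi(u)\in R$ be the element obtained from this sequence by \eqref{eq:store}.

The map $t$ multiplies distances by $z^{-1}$. So if $u\equiv_du'$, then \eqref{eq:lip} gives $f_i(u)\equiv_{d+2}f_i(u')$ for all $i$, and hence $\Phi(u)\equiv_{d+2}\Phi(u')$. Thus $\Phi$ is a contraction, and it has a fixed point $u$. By \eqref{eq:read}, we have $u_i=f_i(u)$ for every $i$. This proves (a). It also shows that $\Omega_n(u)\subset\Omega$ for every $n$. Each element of $G$ is equal to some $W_n(u)$, so (b) follows from \eqref{eq:factor}.
\end{proof}

\end{document}
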